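\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\ee}{\mathsf e}
\newcommand{\ff}{\mathsf f}
\newcommand{\T}{\mathbb T}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\PGL}{PGL}
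\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{W$^*$-Superrigidity for the Plane Cremona Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an algebraically closed field which is not the algebraic closure of a finite field, and let $\Cr_2(K)$ be the group of birational transformations of the projective plane over $K$. We prove that $\Cr_2(K)$ is W$^*$-superrigid: up to unitary conjugacy, every isomorphism between its von Neumann algebra and that of an arbitrary group comes from an isomorphism of groups. Consequently, the II$_1$ factor $L(\Cr_2(K))$ determines $K$ and has outer automorphism group $\Aut(K)$, and $\Cr_2(K)$ is C$^*$-superrigid. The proof combines a height estimate of Chifan and Ioana with an intertwining theorem for groups acting on CAT(0) cube complexes of arbitrary dimension.
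\end{abstract}

\maketitle

\section{Introduction}

The left regular representation $\{u_g\}_{g\in\G}$ of a discrete group $\G$ generates a von Neumann algebra $L(\G)$. By a theorem of Murray and von Neumann, this is a II$_1$ factor exactly when $\G$ is non-trivial and has infinite non-trivial conjugacy classes (icc). The group $\G$ is called \emph{W$^*$-superrigid} if $L(\G)\cong L(\La)$ implies $\G\cong\La$, for every group $\La$. A basic problem is to decide which of the groups that occur in geometry and arithmetic have this property.

Many do not. All countable icc amenable groups have the same factor \cite{Co76}. It has recently been announced that $L(\mathbb F_2)\cong L(\mathbb F_3)$ \cite{OA26a}, and examples found independently by OpenAI and by Zhou show that property (T) does not guarantee W$^*$-superrigidity (see \cite{Zh26,OA26c}).

The first W$^*$-superrigid icc groups were generalized wreath products, obtained by Ioana, Popa and Vaes \cite{IPV13} through Popa's deformation/rigidity theory. Later examples include other wreath products \cite{BV14}, the amalgamated free products of Chifan and Ioana \cite{CI18}, iterated amalgams and HNN extensions \cite{CDD20}, and wreath-like products with property (T) \cite{CIOS23}. These groups were designed with rigidity in mind. For classical groups, the preprints \cite{OA26b,OA26c} announce the W$^*$-superrigidity of icc property (T) lattices over local fields of characteristic zero.

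Here we solve the problem for the \emph{plane Cremona group} $\Cr_2(K)=\operatorname{Bir}(\mathbb P^2_K)$. This group is very different from a higher rank lattice. It is acylindrically hyperbolic \cite{CL13,Lo16,DGO17}, and it acts with unbounded orbits on an infinite dimensional CAT(0) cube complex \cite{LU21}. On the other hand, it is rigid as an abstract group: D\'eserti \cite{De06} proved that every automorphism of $\Cr_2(\mathbb C)$ is inner up to an automorphism of the field. We show that this rigidity persists in the von Neumann algebra.

\begin{main}\label{A}
Let $K$ be an algebraically closed field which is not algebraic over a finite field, and view $\G=\Cr_2(K)$ as a discrete group. Let $\La$ be any group, with canonical unitaries $\{v_h\}_{h\in\La}$, and let $\theta:L(\G)\to L(\La)$ be a $*$-isomorphism.

Then there are a group isomorphism $\delta:\G\to\La$ and a unitary $w\in L(\La)$ such that
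$$\theta(u_g)=wv_{\delta(g)}w^*\quad\text{for all }g\in\G.$$
\end{main}

The theorem applies to $\overline{\mathbb Q}$ and $\overline{\mathbb F_p(t)}$, for which $L(\G)$ has separable predual, as well as to $\mathbb C$. We know of no earlier rigidity result for the factors $L(\Cr_2(K))$. The proof does not use \cite{OA26b,OA26c}.

\begin{Remark}
The field $\overline{\mathbb F}_p$ is excluded because we need an infinite subgroup of $\PGL_3(K)$ with property (T). We do not know whether $\Cr_2(\overline{\mathbb F}_p)$ is W$^*$-superrigid.
\end{Remark}

Theorem \ref{A} yields a classification of these factors and the von Neumann algebraic form of D\'eserti's theorem.

\begin{mcor}\label{B}
Let $K,K'$ be fields as in Theorem \ref{A}. Then $L(\Cr_2(K))\cong L(\Cr_2(K'))$ if and only if $K\cong K'$. Moreover, $\Out(L(\Cr_2(K)))\cong\Aut(K)$. In particular,
$$\Out(L(\Cr_2(\overline{\mathbb Q})))\cong\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q).$$
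\end{mcor}

As in \cite{CI18}, uniqueness of the trace transfers the result to reduced C$^*$-algebras.

\begin{mcor}\label{C}
Let $\G$ be as in Theorem \ref{A}, let $\La$ be any group, and let $\theta:C^*_r(\G)\to C^*_r(\La)$ be a $*$-isomorphism. Then $\theta$ has the form described in Theorem \ref{A}. In particular, $\La\cong\G$.
\end{mcor}

\subsection*{Comments on the proof of Theorem \ref{A}}
The guiding idea comes from \cite[Theorem 5.1]{CI18}. Suppose that one can locate the algebras of two commuting subgroups and of a subgroup sitting diagonally in their product. Then the elements of the diagonal subgroup are uniformly close to elements with bounded $\ell^1$-norm, and therefore have a large Fourier coefficient. The amalgams of \cite{CI18} were built to contain such a configuration. The Cremona group contains one naturally: three lines in a unipotent subgroup $K^2$ of $H=\PGL_3(K)$.

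Assume that $M=L(\G)=L(\La)$, and let $\Delta:M\to M\bar\otimes M$ be the comultiplication $\Delta(v_h)=v_h\otimes v_h$ of \cite{PV10}. The first step is to locate $\Delta(L(H))$. For this we extend the intertwining theorem of Ioana, Peterson and Popa \cite[Theorem 4.3]{IPP08} from trees to arbitrary commensurating actions (Theorem \ref{cube}). The outcome, Proposition \ref{vertex}, is an analogue of Cantat's theorem that infinite Kazhdan subgroups of $\Cr_2(\mathbb C)$ are conjugate into $\PGL_3(\mathbb C)$ \cite{Ca11}; see also \cite{CC19}.

In the second step we attach to each subgroup of $H$ a projection valued measure on algebraic subgroups, which we call its hull. It is modelled on Zimmer's algebraic hull of a cocycle \cite{Zi84} and on its treatment by Bader and Furman \cite{BaF20}. We show that the hull of a root subgroup has dimension one (Theorem \ref{dim}). Here it is essential that the centralizers of the root subgroups generate all of $\G$.

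Finally, in Section \ref{proofA}, the estimate from \cite{CI18} and a theorem of Krogager and Vaes allow us to conjugate $H$ into $\T\La$. Two quadratic transformations then carry this conclusion from $H$ to $\G$.

\section{Preliminaries}

\subsection{Terminology}
Groups and fields are countable until Section \ref{uncountable}. For a tracial von Neumann algebra $(M,\tau)$ we put $\|x\|_2=\tau(x^*x)^{1/2}$, and we denote by $(M)_R$ the ball of radius $R$ for the operator norm. We write $C_\G(\cdot)$ and $N_\G(\cdot)$ for centralizers and normalizers, and $\G_x$ for the stabilizer of a point $x$. The lower central series of a group $C$ is denoted by $\gamma_j(C)$, and its intersection by $\gamma_\infty(C)$.

In the spirit of \cite{HPV13}, we call a group \emph{anti-Kazhdan} if it has a finite subnormal series whose quotients have the Haagerup property. This condition passes to subgroups, and it fails for infinite groups with property (T).

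\subsection{The Cremona group}\label{cremona}
Let $K$ be algebraically closed, $\G=\Cr_2(K)$ and $H=\PGL_3(K)$. We use the affine coordinates $(x,y)=[x:y:1]$, and we denote a birational map by the image of $(x,y)$. Put $\iota=(x,1/y)$. We need the following known facts.

\begin{itemize}
\item[(C1)] By the Noether--Castelnuovo theorem, $\G$ is generated by $H$ and $(1/x,1/y)$, hence by $H$ and $\iota$. As $\iota$ lies in a copy of $\PGL_2(K)$, the group $\G$ is generated by infinite simple groups. So it is perfect and has no proper subgroup of finite index.
\item[(C2)] Let $\cE$ be the set of local rings $\mathcal O_{S,p}\subseteq K(x,y)$, where $S$ is a smooth projective model of $K(x,y)$ and $p\in S$ is a closed point. Let $Z\subseteq\cE$ consist of the points of $\mathbb P^2$ and the points infinitely near to them. For $g\in\G$, the cardinality of $Z\sd gZ$ is the total number of base points of $g$ and $g^{-1}$, which is finite. A subgroup of $\G$ on which this number is bounded is contained in $\Aut(S)$, for some smooth projective model $S$ \cite{LU21}.
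\item[(C3)] The group $\G$ carries a Zariski topology. Conjugations are homeomorphisms, and $H$ is a closed subgroup which inherits its usual topology \cite{BlF13}.
\item[(C4)] For a finitely generated unital subring $R\subseteq K$, the image $H_R<H$ of the elementary group $EL_3(R)$ has property (T). This is due to Shalom and Vaserstein; see \cite{EJ10}. The group $H$ is the directed union of the groups $H_R$.
\end{itemize}

\begin{lem}\label{anti}
The following groups are anti-Kazhdan:
\begin{enumerate}
\item every proper closed subgroup of $H$;
\item $H\cap gHg^{-1}$, for $g\in\G\setminus H$, and $C_H(g)$, for $g\in\G\setminus\{e\}$;
\item $\Aut(S)$, for every smooth projective rational surface $S\not\cong\mathbb P^2$.
\end{enumerate}
In particular, $N_\G(H)=H$, $C_\G(H)=\{e\}$, and $\G$ is icc.
\end{lem}

{\it Proof.}
The group $\PGL_2(F)$ has the Haagerup property for every countable field $F$, by \cite{GHW05}.

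(1) The identity component is an extension of a semisimple group of dimension less than $8$ by a solvable group. All simple factors of such a semisimple group have type $A_1$.

(2) If $g\notin H$, then $H\cap gHg^{-1}$ preserves the non-empty finite indeterminacy set of $g^{-1}$. It thus lies in a proper closed subgroup of $H$, and it contains $C_H(g)$. If $e\neq g\in H$, then $C_H(g)$ is a proper closed subgroup.

(3) The image of $\Aut(S)$ in $GL(\operatorname{Pic}S)$ is a discrete subgroup of some $O(1,r)$, so it has the Haagerup property. Since $S$ dominates a Hirzebruch surface, it has a morphism to $\mathbb P^1$ with generic fiber $\mathbb P^1_{K(t)}$. The kernel of the action on $\operatorname{Pic}S$ preserves the class of a fiber, hence the fibration. It therefore maps to $\PGL_2(K)$ with kernel contained in $\PGL_2(K(t))$.

The last sentence follows from (2) and (C1).
\hfill$\blacksquare$

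\begin{lem}\label{central}
Let $D$ be a connected linear algebraic group, and let $L_1,\dots,L_m$ be closed connected normal subgroups with $L_iL_j=D$ for $i\neq j$. Then $\gamma_\infty(L_i)=\gamma_\infty(D)$ for all but at most $\dim D$ indices $i$.
\end{lem}

{\it Proof.}
Take a maximal chain $\{e\}=D_0\subsetneq\dots\subsetneq D_r=D$ of closed connected normal subgroups of $D$. A factor $D_k/D_{k-1}$ which is not centralized by $D$ is centralized by at most one $L_i$. Discard these $L_i$, of which there are at most $r\leq\dim D$, and let $L$ be one of the others.

For every non-central factor, maximality gives $D_k=[L,D_k]D_{k-1}$. By induction, $D_k\subseteq\gamma_j(L)D_{k-1}$ for all $j$. The series $\gamma_j(L)$ is eventually constant, so our chain becomes a central series in $D/\gamma_\infty(L)$. Hence $\gamma_\infty(D)\subseteq\gamma_\infty(L)$.
\hfill$\blacksquare$

\subsection{Popa's intertwining technique}\label{popa}
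In this subsection and the next, $\G$ is any countable group, $N$ is a tracial von Neumann algebra, and $\cM=N\bar\otimes L(\G)$. We fix a homomorphism $\pi$ from some group to $\mathcal U(\cM)$, and $A,B$ denote subgroups of its domain. We write $u_g$ for $1\otimes u_g$, and $\rho_g\xi=\xi u_g^*$ for $\xi\in L^2(\cM)$. For $Y\subseteq\G$, let $P_Y$ be the projection of $L^2(\cM)$ onto $L^2(N)\otimes\ell^2(Y)$.

For $C<\G$, put $\cM_C=N\bar\otimes L(C)$. The basic construction $\cB_C=\langle\cM,P_C\rangle$ is the commutant of the right action of $\cM_C$. Its trace is $\Tr(T)=\sum_{g\in\G/C}\langle Tu_g,u_g\rangle$. The span of $\cM P_C\cM$ is dense in $L^2(\cB_C,\Tr)$, and
\begin{equation}\label{HS}
\|Tx\|_2\leq\|T\|_{2,\Tr}\|x\|\quad\text{for }T\in\cB_C,\ x\in\cM.
\end{equation}

Call $\Xi\subseteq L^2(\cM)$ \emph{$C$-small} if for every $\varepsilon>0$ there are a finite set $F\subseteq\G$ and $R>0$ such that $\Xi$ lies within $\varepsilon$ of $\sum_{g\in F}u_g(\cM_C)_R$. Every orbit $\pi(A)\xi$ is $\G$-small. A $\G$-small set $\Xi$ is $C$-small if and only if $\inf_F\sup_{\eta\in\Xi}\|\eta-P_{FC}\eta\|_2=0$, where $F$ ranges over finite sets.

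Let $\ee(A,C)\in\cB_C$ be the projection onto the closed right $\cM_C$-module of vectors $\xi$ such that $\pi(A)\xi$ is $C$-small (compare \cite[Section 2]{Va13}). It decreases with $A$, increases with $C$, and is unchanged if $C$ is replaced by a subgroup of finite index. We have
$$\pi(b)\ee(A,C)\pi(b)^*=\ee(bAb^{-1},C),\qquad\rho_g\ee(A,C)\rho_g^*=\ee(A,gCg^{-1}).$$
Parts (1) and (2) of the next lemma are a form of Popa's criterion \cite[Theorem 2.1]{Po06b}. In his notation, $\ee(A,C)\neq0$ means that $\pi(A)''\prec_{\cM}\cM_C$.

\begin{lem}\label{basic}
\begin{enumerate}
\item $\ee(A,C)$ is the supremum of the finite trace projections in $\pi(A)'\cap\cB_C$.
\item If $\ee(A,C_i)\xi=0$ for $i=1,\dots,m$, then $\inf_{a\in A}\sum_i\|P_{FC_i}\pi(a)\xi\|_2^2=0$ for every finite $F\subseteq\G$.
\item Every finite trace projection in $\pi(A)'\cap\cB_D$ commutes with $\ee(A,C)$. Moreover, $\ee(A,C)\ee(A,D)=\ee(A,C\cap D)$.
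\item If $\pi(B)\xi$ is $C$-small and lies in the range of $\ee(A,C)$, then $\pi(A)\pi(B)\xi$ is $C$-small.
\end{enumerate}
\end{lem}

{\it Proof.}
Left multiplication by an element of $\cM$ preserves $C$-smallness. So does $P_D$, since it contracts the operator norm and commutes with $P_{FC}$. By \eqref{HS} and density, a finite trace projection in $\cB_D$ preserves $C$-smallness, and it maps $\G$-small sets to $D$-small sets.

(1) and (2). Let $\ee'(A,C)$ be the supremum in (1). We have just seen that $\ee'(A,C)\leq\ee(A,C)$. Suppose that $\ee'(A,C_i)\xi=0$ for all $i$. Let $(T_i)_i$ be the element of minimal norm in the closed convex hull of the tuples $(\pi(a)^*P_{FC_i}\pi(a))_i$, $a\in A$, in $\bigoplus_iL^2(\cB_{C_i},\Tr)$. Each $T_i$ is positive, square integrable and commutes with $\pi(A)$. Hence $T_i\xi=0$, and the infimum in (2) is zero. In particular, a vector in the range of $\ee(A,C)-\ee'(A,C)$ must vanish.

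(3) The first assertion follows from the first paragraph. By (1), $\ee(A,C)$ and $\ee(A,D)$ commute. It remains to note that $FC\cap F'D$ is a finite union of cosets of $C\cap D$ whenever $F,F'$ are finite.

(4) Applying $\ee(A,C)$, we see that $\pi(B)\xi$ lies within $\varepsilon$ of a set $\sum_{g\in F}\xi_g(\cM_C)_R$, where $\xi_g=\ee(A,C)u_g$. Each orbit $\pi(A)\xi_g$ is $C$-small, and the conclusion follows.
\hfill$\blacksquare$

\medskip
An \emph{observable} with values in a countable $\G$-set $X$ is a family $(f_x)_{x\in X}$ of mutually orthogonal projections on $L^2(\cM)$ which commute with the right action of $N$ and satisfy $\rho_gf_x\rho_g^*=f_{gx}$. It is \emph{complete} if $\sum_xf_x=1$, and \emph{$A$-invariant} if every $f_x$ commutes with $\pi(A)$. Observables can be pushed forward under $\G$-equivariant maps.

We treat finitely many commuting complete observables as random variables. A \emph{joint value} is a tuple for which the product of the corresponding projections is non-zero. We write $[\,\text{condition}\,]$ for the sum of these products over the tuples satisfying the condition, and we say that the condition holds if this sum is $1$. If the condition is $\G$-invariant, then the sum commutes with the right action of $\cM$, so it belongs to $\cM$.

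\begin{lem}\label{obs}
Let $(f_x)$ be an $A$-invariant observable. Then $f_x\leq\ee(A,\G_x)$, and $f_x$ commutes with $\ee(A,C)$ for every $C<\G$.
\end{lem}

{\it Proof.}
We have $f_x\in\cB_{\G_x}$ and $\Tr(f_x)=\sum_{g\in\G/\G_x}\langle f_{gx}1,1\rangle\leq1$. Now apply Lemma \ref{basic}.
\hfill$\blacksquare$

\medskip
The next lemma is a standard deformation/rigidity argument, going back to \cite{Po06a}; see also \cite{HPV13}.

\begin{lem}\label{haag}
Assume that $A$ has property (T). If $C'$ is normal in $C$ and $C/C'$ has the Haagerup property, then $\ee(A,C)=\ee(A,C')$.
\end{lem}

{\it Proof.}
Let $f\in\pi(A)'\cap\cB_C$ be a finite trace projection. Identify $\cB_C$ with $\mathbb B(\ell^2(\G/C))\bar\otimes N\bar\otimes L(C)$ and expand $\pi(a)f=\sum_{s\in C}y_s(a)\otimes u_s$. Let $\varphi_n$ be normalized positive definite $c_0$ functions on $C/C'$ which tend to $1$ pointwise. The functions
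$$a\mapsto\sum_{s\in C}\varphi_n(sC')\|y_s(a)\|_2^2$$
are positive definite on $A$, being coefficients of the conjugation action on the bimodule defined by $\varphi_n$. They tend to $\Tr(f)$ pointwise, hence uniformly.

So, up to an arbitrarily small error in $\|\cdot\|_{2,\Tr}$, all the elements $\pi(a)f$ are supported on finitely many cosets of $C'$. Since $\pi(a)f=f\pi(a)f$, they are also supported on finitely many matrix rows, up to such an error. Looking at columns, we get that $\pi(A)fu_g$ is $C'$-small for every $g\in\G$. Thus $f\leq\ee(A,C')$.
\hfill$\blacksquare$

\subsection{Intertwining for commensurating actions}
Let $\G$ act on a countable set $\cE$, and let $Z\subseteq\cE$ be such that $|g|:=|Z\sd gZ|$ is finite for all $g\in\G$. Let $\cV$ be the countable $\G$-set of all $X\subseteq\cE$ with $X\sd Z$ finite. For an action on a CAT(0) cube complex, one takes for $Z$ the set of half-spaces containing a given vertex.

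\begin{theorem}\label{cube}
If $A$ has property (T), then $\bigvee_{X\in\cV}\ee(A,\G_X)=1$.
\end{theorem}

{\it Proof.}
The projection $z=1-\bigvee_X\ee(A,\G_X)$ commutes with $\pi(A)$ and with the right action of $\cM$, so $z\in\pi(A)'\cap\cM$. The functions $g\mapsto\exp(-t|g|)$ are positive definite for $t>0$. Using property (T) as in Lemma \ref{haag}, we get
\begin{equation}\label{ball}
\lim_{R\to\infty}\ \sup_{a\in A}\|P_{\{|g|>R\}}\pi(a)z\|_2=0.
\end{equation}
For $\Omega\subseteq\cE$ finite and $k\geq0$, put $Y(\Omega,k)=\{g\in\G:|(Z\sd gZ)\setminus\Omega|<k\}$. We prove by induction on $k$ that
\begin{equation}\label{escape}
\inf_{a\in A}\|P_{Y(\Omega,k)}\pi(a)z\|_2=0\quad\text{for every finite }\Omega\subseteq\cE.
\end{equation}
Taking $\Omega=\emptyset$ and comparing with \eqref{ball} will then give $z=0$.

The case $k=0$ is trivial. Assume \eqref{escape} for $k$. Since $Y(\Omega,k)$ increases with $\Omega$, there is a sequence $a_n\in A$ such that $\|P_{Y(\Omega,k)}\pi(a_n)z\|_2\to0$ for all $\Omega$. Let $\mathcal K$ be the Hilbert space ultrapower of $L^2(\cM)$ along a free ultrafilter on $\mathbb N$. Bounded operators on $L^2(\cM)$ act diagonally on $\mathcal K$. The vector $\xi=(\pi(a_n)z)_n\in\mathcal K$ satisfies $z\xi=\xi$, and $\|x\xi\|\leq\|x\|_2$ for $x\in\cM$.

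The map $g\mapsto gZ$ gives a homomorphism $C(2^{\cE})\to\ell^\infty(\G)$, hence a representation of $C(2^{\cE})$ on $\mathcal K$. Let $p_X\in\mathbb B(\mathcal K)$ be the spectral projection of the point $X\in\cV$. It is the infimum in $\mathbb B(\mathcal K)$ of the projections $P_{\{g\,:\,gZ\cap\Omega=X\cap\Omega\}}$, over finite sets $\Omega$. It commutes with $N$ and with every $P_Y$, and $u_sp_Xu_s^*=p_{sX}$. The sets $\{X:|X\sd Z|\leq R\}$ are closed and countable, so \eqref{ball} gives $\xi=\sum_{X\in\cV}p_X\xi$.

\begin{claim}\label{walls}
Let $X\in\cV$, and let $\Omega\subseteq\cE$ be finite.
\begin{enumerate}
\item If $x\in\cM$ is supported on a finite subset of $\G$, then $\|xp_X\xi\|\leq\|x\|_2$.
\item If $s\in\G$ and $Z\sd sX\not\subseteq\Omega$, then $P_{Y(\Omega,k+1)}u_sp_X\xi=0$.
\end{enumerate}
\end{claim}

{\it Proof of Claim \ref{walls}.}
(1) Write $x=\sum_{s\in\G/\G_X}u_sx_s$, where each $x_s$ is finitely supported in $\G_X$. The vectors $u_sx_sp_X\xi=u_sp_Xx_s\xi$ are mutually orthogonal, and their norms are at most $\|x_s\|_2$.

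(2) Put $\Omega'=(Z\sd X)\cup s^{-1}(\Omega\cup(Z\sd sX))$. Then $p_X\xi$ lies in the range of $P_Y$, where $Y$ is the set of $g\notin Y(\Omega',k)$ such that $gZ\cap\Omega'=X\cap\Omega'$. For $g\in Y$, the set $X\sd gZ$ is disjoint from $\Omega'$ and has at least $k$ elements. So $sX\sd sgZ$ has at least $k$ elements and is disjoint from $\Omega\cup(Z\sd sX)$. Thus $Z\sd sgZ$ is the disjoint union of $Z\sd sX$ and $sX\sd sgZ$, and it has at least $k+1$ elements outside $\Omega$.
\hfill$\square$

\medskip
Fix $\Omega$ and $\varepsilon>0$. Choose a finite non-empty $\cF\subseteq\cV$ with $\|\xi-\sum_{X\in\cF}p_X\xi\|\leq\varepsilon$. The set
$$Y_0=\{s\in\G:Z\sd sX\subseteq\Omega\text{ for some }X\in\cF\}$$
is a finite union of left cosets of the groups $\G_X$. By Lemma \ref{basic}(2), there is $a\in A$ with $\|P_{Y_0}\pi(a)z\|_2\leq\varepsilon/|\cF|$. By Kaplansky's theorem, there is a finitely supported $x\in(\cM)_1$ with $\|x-\pi(a)z\|_2\leq\varepsilon/|\cF|$. Put $x_0=P_{Y_0}(x)$, so that $\|x_0\|_2\leq2\varepsilon/|\cF|$. Part (1) of the claim gives
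$$\Big\|\pi(a)\xi-\sum_{X\in\cF}(x-x_0)p_X\xi\Big\|\leq4\varepsilon.$$
By part (2), $P_{Y(\Omega,k+1)}$ annihilates the sum. Hence $\|P_{Y(\Omega,k+1)}\pi(aa_n)z\|_2<5\varepsilon$ for some $n$. This proves \eqref{escape} for $k+1$.
\hfill$\blacksquare$

\subsection{Heights}\label{heights}
For $x=\sum_gx_gu_g$ in a group von Neumann algebra $L(G)$, put $h_G(x)=\max_g|x_g|$ and $\|x\|_{\ell^1}=\sum_g|x_g|$. The following theorem of Krogager and Vaes extends \cite[Theorem 3.1]{IPV13}.

\begin{theorem}[{\cite[Theorem 4.1]{KV17}}]\label{KV}
Let $G$ be a countable group, $q\in L(G)$ a non-zero projection, and $\mathcal G<\mathcal U(qL(G)q)$ a subgroup. Assume that
\begin{enumerate}
\item the conjugation representation of $\mathcal G$ on $L^2(qL(G)q)\ominus\mathbb Cq$ is weakly mixing;
\item $\mathcal G''\nprec L(C_G(s))$ for every $s\in G\setminus\{e\}$;
\item $\inf_{v\in\mathcal G}h_G(v)>0$.
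\end{enumerate}
Then $q=1$, and $w\mathcal Gw^*\subseteq\T G$ for some unitary $w\in L(G)$.
\end{theorem}

Call $\Xi\subseteq(L(G))_1$ \emph{tight} if for every $\varepsilon>0$ there is $\kappa$ such that each $x\in\Xi$ satisfies $\|x-x'\|_2\leq\varepsilon$ for some $x'$ with $\|x'\|_{\ell^1}\leq\kappa$. Finite sets are tight. The product of two tight sets is tight, because
$$\|xy-x'y'\|_2\leq\|x-x'\|_2+\|x'\|_{\ell^1}\|y-y'\|_2.$$
Since $|\langle x,x'\rangle|\leq h_G(x)\|x'\|_{\ell^1}$, the height is bounded away from $0$ on any tight set on which $\|\cdot\|_2$ is bounded away from $0$.

We will also use the following variant of \cite[Lemma 5.3]{CI18}.

\begin{lem}\label{extend}
Let $\mathcal D<\T G$ be a subgroup with no proper subgroup of finite index, such that $\mathcal D'\cap L(G)=\mathbb C1$. If $w\in\mathcal U(L(G))$ satisfies $w\mathcal Dw^*\subseteq\T G$, then $w\in\T G$.
\end{lem}

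{\it Proof.}
For $d\in\mathcal D$, let $\delta_1(d)$ and $\delta_2(d)$ be the images in $G$ of $d$ and $wdw^*$. The moduli of the Fourier coefficients of $w$ are invariant under the action $d\cdot k=\delta_2(d)k\delta_1(d)^{-1}$. Thus every $k$ in the support of $w$ has a finite orbit, and is therefore fixed. If $k,k'$ lie in the support, then $u_{k^{-1}k'}$ commutes with $\mathcal D$, so $k=k'$.
\hfill$\blacksquare$

\section{Identification of Algebraic Subgroups via W$^*$-Equivalence}

\begin{assumption}\label{ass}
$K$ is a countable field as in Theorem \ref{A}, $\G=\Cr_2(K)$, $H=\PGL_3(K)$, and $M=L(\G)=L(\La)$. We use the notation of Section \ref{popa} with $N=M$, $\cM=M\bar\otimes M$ and $\pi(g)=\Delta(u_g)$, where $\Delta(v_h)=v_h\otimes v_h$ for $h\in\La$.
\end{assumption}

The goal of this section is Theorem \ref{dim}. We start with two standard properties of the comultiplication; see \cite[Proposition 7.2]{IPV13}.

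\begin{lem}\label{comult}
\begin{enumerate}
\item If $A<\G$ is infinite, then $\ee(A,\{e\})=0$.
\item If $C<\G$ is a proper subgroup, then $\ee(\G,C)=0$.
\end{enumerate}
\end{lem}

{\it Proof.}
(1) For $x\in M$ and $h,k\in\La$ we have
$$(\mathrm{id}\otimes\tau)\big((1\otimes v_k^*)\Delta(u_a)(x\otimes v_h)\big)=\tau(u_av_{hk^{-1}})\,v_{kh^{-1}}x,$$
which tends to $0$ as $a\to\infty$. By density, $\|P_F\pi(a)\xi\|_2\to0$ for all finite $F$ and all $\xi$.

(2) Let $f\in\cB_C=M\bar\otimes\langle M,e_{L(C)}\rangle$ be a non-zero finite trace projection commuting with $\Delta(M)$. Then $T=(\tau\otimes\mathrm{id})(f)$ commutes with every $v_h$, hence with $M$. Thus $\Tr(f)=[\G:C]\langle T1,1\rangle$. So $C$ has finite index, contradicting (C1).
\hfill$\blacksquare$

\begin{prop}\label{vertex}
We have $\ee(H,C)=0$ for every anti-Kazhdan subgroup $C<\G$. The projections $\ee(H,gHg^{-1})$, $g\in\G/H$, are mutually orthogonal and have sum $1$.
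\end{prop}

{\it Proof.}
The field $K$ contains $\mathbb Z$ or $\mathbb F_p[t]$. Let $R\subseteq K$ be any infinite finitely generated subring. By (C4), Lemma \ref{haag} and Lemma \ref{comult}(1), $\ee(H_R,C)=0$ whenever $C$ is anti-Kazhdan. This gives the first assertion.

Apply Theorem \ref{cube} to $H_R$ and the action in (C2). The function $|g|$ is bounded on each $\G_X$, so $\G_X\subseteq\Aut(S)$ for some model $S$. By Lemma \ref{anti}(3), $\G_X$ is anti-Kazhdan or is contained in a conjugate of $H$. Hence the projections $\ee(H_R,gHg^{-1})$, $g\in\G/H$, have supremum $1$. They are mutually orthogonal by Lemmas \ref{basic}(3) and \ref{anti}(2).

These projections decrease as $R$ grows, and their sum is always $1$. So they do not depend on $R$, and they form an $H$-invariant observable. By Lemma \ref{obs}, they are equal to $\ee(H,gHg^{-1})$.
\hfill$\blacksquare$

\medskip
Let $\cS$ be the countable set of closed connected subgroups of conjugates of $H$, on which $\G$ acts by conjugation. By (C3), if $C,D\in\cS$, then $C\cap D$ is closed in $C$, and its identity component belongs to $\cS$. For $A<H$ and $C\in\cS$, put
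$$\ff(A,C)=\ee(A,C)-\bigvee_{D\in\cS,\ D\subsetneq C}\ee(A,D).$$
By Lemma \ref{basic}(3), these projections are mutually orthogonal. Induction on the dimension gives $\ee(A,C)=\sum_{D\subseteq C}\ff(A,D)$. By Proposition \ref{vertex}, the family $\wh A=(\ff(A,C))_{C\in\cS}$ is a complete observable. We call it the \emph{hull} of $A$. It is invariant under the whole normalizer $N_\G(A)$. The values of $\wh H$ are conjugates of $H$, and $\wh A\neq\{e\}$ holds whenever $A$ is infinite.

\begin{lem}\label{hull}
Let $A,B<H$.
\begin{enumerate}
\item If $A\subseteq B$, then $\wh A$ and $\wh B$ commute, and $\wh A\subseteq\wh B$.
\item If $B$ normalizes $A$, then $\wh A$ and $\wh B$ commute, and $\wh B$ normalizes $\wh A$.
\item If $A$ and $B$ normalize each other, then $\wh{AB}=\wh A\,\wh B$.
\end{enumerate}
\end{lem}

{\it Proof.}
(1) The observable $\wh B$ is $A$-invariant, so it commutes with $\wh A$ by Lemma \ref{obs}. The inclusion follows from $\ee(B,C)\leq\ee(A,C)$. In particular, every hull commutes with $\wh H$. So the groups in any joint value of commuting hulls lie in a single conjugate of $H$.

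(2) The observable $\wh A$ is $B$-invariant. By Lemma \ref{obs}, it commutes with $\wh B$, and
$$\ff(A,C)\ff(B,D)\leq\ee(B,N_\G(C))\,\ee(B,D)=\ee(B,N_D(C)).$$
If the left side is non-zero, the definition of $\ff(B,D)$ forces the closed subgroup $N_D(C)$ to equal $D$.

(3) Let $(C_1,C_2,D)$ be a joint value of $(\wh A,\wh B,\wh{AB})$. By (1) and (2), $C=C_1C_2$ belongs to $\cS$ and $C\subseteq D$. The projection $\ff(A,C_1)\ff(B,C_2)$ commutes with $\pi(AB)$ and lies under $\ee(A,C)$ and $\ee(B,C)$. By Lemma \ref{basic}(4), it lies under $\ee(AB,C)$. Hence $D\subseteq C$.
\hfill$\blacksquare$

\medskip
Let $U_1,\dots,U_6$ be the root subgroups of $H$ in the matrix positions $12,13,23,21,31,32$, with indices read modulo $6$. Consecutive root subgroups commute, and $[U_{i-1},U_{i+1}]=U_i$. Put $W_i=U_iU_{i+1}\cong K^2$.

By a \emph{pencil} we mean a triple $(W,E,U)$ equal to $(W_i,U_i,U_{i+2})$ or to $(W_i,U_{i+1},U_{i-1})$. In both cases $U$ normalizes $W$, and the conjugates $E_t=tEt^{-1}$, $t\in U$, are pairwise distinct lines in $W$. By Lemma \ref{hull}, the hulls $\wh E_t$ and $\wh W$ all commute, and
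\begin{equation}\label{pencil}
\wh E_s\wh E_t=\wh W\quad\text{for all }s\neq t\text{ in }U.
\end{equation}

\begin{theorem}\label{dim}
Under Assumption \ref{ass}, we have $\dim\wh U_1=1$ and $\dim\wh W_1=2$.
\end{theorem}

{\it Proof.} We divide the proof into three claims and a dimension count.

\begin{claim}\label{nilp}
$\wh W_i$ is nilpotent for every $i$.
\end{claim}

{\it Proof of Claim \ref{nilp}.}
Let $(W,E,U)$ be a pencil and put $p_t=[\gamma_\infty(\wh E_t)\neq\gamma_\infty(\wh W)]\in\cM$. These projections are conjugate under $\pi(U)$, so they have the same trace. By \eqref{pencil} and Lemma \ref{central}, the sum of any finitely many of them is at most $8$. As $U$ is infinite, they all vanish.

It follows that the twelve observables $\gamma_\infty(\wh U_i)$ and $\gamma_\infty(\wh W_i)$ coincide. This common observable is invariant under every $U_i$, hence under $H$. It is also invariant under $\iota$, because $\iota$ centralizes $U_2=\{(x+\beta,y):\beta\in K\}$. By (C1), it is $\G$-invariant. By Lemmas \ref{obs} and \ref{comult}(2), each of its values $C\in\cS$ is normal in $\G$, and therefore contained in $H$. Since $H$ is simple and is not normal in $\G$, we get $C=\{e\}$.
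\hfill$\square$

\begin{claim}\label{wander}
For every pencil $(W,E,U)$ and every $C\in\cS$, the projection $[\wh E=C,\ \wh W\neq C]$ is orthogonal to $\ee(U,N_\G(C))$.
\end{claim}

{\it Proof of Claim \ref{wander}.}
The projections $q_t=[\wh E_t=C,\ \wh W\neq C]=\pi(t)q_e\pi(t)^*$ belong to $\cB_{N_\G(C)}$. They are mutually orthogonal by \eqref{pencil}. If $f\in\pi(U)'\cap\cB_{N_\G(C)}$ is a finite trace projection, then $\Tr(fq_tf)$ is independent of $t$ and summable over $U$. Hence $q_ef=0$, and Lemma \ref{basic}(1) applies.
\hfill$\square$

\begin{claim}\label{strict}
$\wh U_1\neq\wh W_1$.
\end{claim}

{\it Proof of Claim \ref{strict}.}
Put $p_i=[\wh U_i=\wh W_i]\in\cM$. The hulls $\wh U_{i-1},\wh W_{i-1},\wh U_i,\wh W_i$ commute by Lemma \ref{hull}. Consider a joint value with $\wh U_i=\wh W_i=D$ and $\wh U_{i-1}=C$. Since $U_i$ centralizes $U_{i-1}$, the group $D$ normalizes $C$. The projection of this joint value therefore lies under
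$$\ee(W_i,D)\leq\ee(U_{i+1},N_\G(C)).$$
Claim \ref{wander}, applied to $(W_{i-1},U_{i-1},U_{i+1})$, shows that $\wh W_{i-1}=C$ at this joint value. Thus $p_i\leq p_{i-1}$. Going around the six indices, we see that all the $p_i$ are equal to one projection $p$. It commutes with every $\pi(U_i)$ and every $\wh U_i$.

Under $p$ we have $\wh U_{i+1}\subseteq\wh W_i=\wh U_i$. That is, $p\,\ee(U_i,C)\leq p\,\ee(U_{i+1},C)$ for all $C\in\cS$. Going around once more, we find that $p\,\ff(U_i,C)$ does not depend on $i$. So $(p\,\ff(U_1,C))_{C\in\cS}$ is an $H$-invariant observable. By Lemma \ref{obs}, for every conjugate $H'$ of $H$,
$$p\,\ff(U_1,C)\,\ff(H,H')\leq\ee(H,N_{H'}(C)).$$
Suppose that the left side is non-zero. Then $C$ is a non-trivial nilpotent subgroup of the simple group $H'$, by Claim \ref{nilp}. So $N_{H'}(C)$ is a proper closed subgroup, and the right side vanishes by Lemma \ref{anti}(1) and Proposition \ref{vertex}. This contradiction shows that $p=0$.
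\hfill$\square$

\medskip
Let $Q=W_1W_2$ be the upper unitriangular group. By Lemma \ref{hull} and Claim \ref{nilp}, $\wh Q$ is a product of two normal nilpotent subgroups, so it is nilpotent. A connected nilpotent subgroup of $\PGL_3(K)$ is the direct product of a torus and a unipotent group. If the torus has dimension $0$, $1$ or $2$, then the unipotent factor has dimension at most $3$, $1$ or $0$, respectively. Hence $\dim\wh Q\leq3$.

Suppose that $(C,D,D)$ is a joint value of $(\wh U_1,\wh W_1,\wh Q)$. Then $D$ normalizes $C$, so the projection of this joint value lies under $\ee(Q,D)\leq\ee(U_3,N_\G(C))$. Since $C\neq D$ by Claim \ref{strict}, this contradicts Claim \ref{wander} for $(W_1,U_1,U_3)$. We conclude that
$$\{e\}\subsetneq\wh U_1\subsetneq\wh W_1\subsetneq\wh Q.$$
These groups are connected, so their dimensions are $0,1,2,3$.
\hfill$\blacksquare$

\section{Proof of Theorem \ref{A}}\label{proofA}

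We identify $L(\G)$ with $L(\La)$ by means of $\theta$. The two traces agree, because $L(\G)$ is a factor. It is enough to find a unitary which conjugates $\T\G$ into $\T\La$. Indeed, both groups are orthonormal bases of $L^2(L(\G))$, so the inclusion is then an equality. The resulting character of $\G$ is trivial by (C1).

\subsection{The diagonal estimate}
We keep Assumption \ref{ass}, put $G=\G\times\G$, and view $\cM$ as $L(G)$. The following proof adapts the computation in the proof of \cite[Theorem 5.1]{CI18}.

\begin{prop}\label{tight}
The set $\pi(H)\subseteq L(G)$ is tight.
\end{prop}

{\it Proof.}
By Gaussian elimination, $H$ is a product of finitely many conjugates of $U_1$. It thus suffices to show that $\pi(U_1)$ is tight. Consider the pencil $(W_1,U_1,U_3)$, with its lines $E_t$ and $E_e=U_1$. By Theorem \ref{dim} and \eqref{pencil}, each $\wh E_t$ has dimension one, and $\wh E_s\neq\wh E_t$ for $s\neq t$. In particular,
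\begin{equation}\label{disjoint}
\sum_{t\in U_3}\|\ff(E_t,C)1\|_2^2\leq1\quad\text{for every }C\in\cS.
\end{equation}

Let $Y\subseteq\G$ be a finite union of left cosets of one-dimensional groups in $\cS$. We call these groups the \emph{directions} of $Y$. Put $Y^\sharp=Y\cap Y^{-1}$, and let $\Pi_Y$ be the projection of $\ell^2(G)$ onto $\ell^2(Y^\sharp\times Y^\sharp)$. The indicator of $Y^\sharp\times Y^\sharp$ is a finite linear combination of indicators of cosets. So $\Pi_Y$ is bounded on $\cM$ for the operator norm. The set $\pi(E_t)$ is closed under adjoints, and its elements are fixed by the flip of $M\bar\otimes M$. Therefore,
$$\sup_{a\in E_t}\|\pi(a)-\Pi_Y\pi(a)\|_2\leq2\sup_{a\in E_t}\|\pi(a)-P_Y\pi(a)\|_2.$$
We say that $Y$ is \emph{$\varepsilon$-good for $t$} if the left side is at most $\varepsilon$.

Since $1=\sum_C\ff(E_t,C)1$, there is an $\varepsilon$-good set for every $t$ and every $\varepsilon>0$. Moreover, let $\cF\subseteq\cS$ be finite. By \eqref{disjoint}, all but finitely many $t$ have an $\varepsilon$-good set with no direction in $\cF$.

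Fix $\varepsilon>0$, and make the following choices in order.
\begin{itemize}
\item Choose $Y_0$ which is $\varepsilon$-good for $e$, and let $\cF$ be its set of directions.
\item Choose $t_1\neq e$ and $Y_1$ which is $\varepsilon$-good for $t_1$ and has no direction in $\cF$. Let $c\geq1$ bound the norm of $\Pi_{Y_1}$ on $\cM$.
\item Choose $t_2\notin\{e,t_1\}$ and $Y_2$ which is $(\varepsilon/c)$-good for $t_2$ and has no direction in $\cF$.
\end{itemize}
Distinct one-dimensional groups in $\cS$ have finite intersection. So there is $\kappa$ such that $|Y_j\cap gY_0|\leq\kappa$ for $j=1,2$ and all $g\in\G$. The sets $S_j=Y_j^\sharp\times Y_j^\sharp\subseteq G$ are symmetric. It follows that the relation
$$\mathcal R=\{(r,s)\in S_1\times S_2:rs\in S_0\}$$
has at most $\kappa^2$ elements in each row and in each column.

Let $d\in U_1$. Write $d=ab$ with $a\in E_{t_1}$ and $b\in E_{t_2}$. Put $x=\Pi_{Y_1}\pi(a)$ and $y=\Pi_{Y_2}\pi(b)$. Then
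$$\|\pi(d)-xy\|_2\leq\|\pi(a)-x\|_2+\|x\|\,\|\pi(b)-y\|_2\leq2\varepsilon,$$
and so $\|\pi(d)-\Pi_{Y_0}(xy)\|_2\leq3\varepsilon$. On the other hand,
$$\|\Pi_{Y_0}(xy)\|_{\ell^1}\leq\sum_{(r,s)\in\mathcal R}|x_r||y_s|\leq\frac12\sum_{(r,s)\in\mathcal R}\big(|x_r|^2+|y_s|^2\big)\leq\kappa^2.$$
As $\kappa$ does not depend on $d$, the set $\pi(U_1)$ is tight.
\hfill$\blacksquare$

\subsection{Countable fields}\label{countable}
We continue under Assumption \ref{ass}.

\begin{claim}\label{irred}
$\pi(H)'\cap\cM=\mathbb C1$.
\end{claim}

{\it Proof of Claim \ref{irred}.}
Let $g\in\G\setminus\{e\}$. For every conjugate $H'$ of $H$, Lemma \ref{anti}(2) and Proposition \ref{vertex} give $\ee(H,C_\G(g))\ee(H,H')=\ee(H,C_{H'}(g))=0$. Hence $\ee(H,C_\G(g))=0$. By Lemma \ref{basic}(2) and flip symmetry, there is a sequence $h_n\in H$ such that the $\ell^2$-mass of $\pi(h_n)$ on any coset of any $C_G(s)$, $s\neq e$, tends to $0$. In particular, $\pi(H)''\nprec L(C_G(s))$ for $s\neq e$.

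By Proposition \ref{tight}, there are $c>0$ and $s_n\in G$ with $|\langle\pi(h_n),u_{s_n}\rangle|\geq c$. The sequence $s_n$ eventually leaves each of the above cosets, so $s_nss_n^{-1}\to\infty$ for every $s\neq e$. Thus $\tau(xu_{s_n}yu_{s_n}^*)\to\tau(x)\tau(y)$ for all $x,y\in\cM$. If $p_1,\dots,p_m\in\pi(H)'\cap\cM$ are projections of trace $1/m$ with sum $1$, then
$$c\leq\Big|\Big\langle\pi(h_n),\sum_jp_ju_{s_n}p_j\Big\rangle\Big|\leq\Big\|\sum_jp_ju_{s_n}p_j\Big\|_2\longrightarrow m^{-1/2}.$$
Hence $\pi(H)'\cap\cM$ is not diffuse. Let $q$ be one of its minimal projections.

We apply Theorem \ref{KV} to $\pi(H)q$. Condition (2) was checked above, and (3) holds because $\pi(H)q$ is tight. For (1), note that $H$ is simple and contains a solvable subgroup which is not virtually abelian. So all its finite dimensional unitary representations are trivial. By the minimality of $q$, the invariant vectors in $L^2(q\cM q)$ are the multiples of $q$. Thus (1) holds, and $q=1$.
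\hfill$\square$

\begin{claim}\label{linear}
There is a unitary $w\in M$ such that $wu_hw^*\in\T\La$ for all $h\in H$.
\end{claim}

{\it Proof of Claim \ref{linear}.}
We apply Theorem \ref{KV} to $\{u_h\}_{h\in H}\subseteq L(\La)$. Since $H$ is infinite and simple and $C_\G(H)=\{e\}$, all the $H$-conjugacy classes in $\G\setminus\{e\}$ are infinite. This gives (1).

Let $k\in\La\setminus\{e\}$. The closed span of $\Delta(M)(1\otimes v_k)\Delta(M)$ in $L^2(\cM)$ is orthogonal to $1$. As an $M$-bimodule, it is isomorphic to $L^2(\langle M,e_{L(C_\La(k))}\rangle)$. By Claim \ref{irred}, it has no non-zero $L(H)$-central vector. This gives (2).

For $g,a,b\in\G$, the Cauchy--Schwarz inequality gives
$$|\langle\Delta(u_g),u_a\otimes u_b\rangle|=\Big|\sum_{k\in\La}\tau(u_gv_k^*)\tau(v_ku_a^*)\tau(v_ku_b^*)\Big|\leq h_\La(u_g).$$
So $h_\La(u_g)\geq h_G(\pi(g))$, and (3) follows from Proposition \ref{tight}.
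\hfill$\square$

\medskip
After conjugating $\La$, we may assume that the group $\G_1=\{g\in\G:u_g\in\T\La\}$ contains $H$. Consider the following subgroups of $H$, where $a,b\in K^\times$ and $\alpha,\beta\in K$:
$$D_1=\{(b^2x+\alpha,\ by+\beta)\},\qquad D_2=\{(ax+\alpha y+\beta,\ by)\}.$$
Each of them is generated by tori. Tori are divisible, so neither group has a proper subgroup of finite index.

Both groups have trivial centralizer in $\G$. To see this, note that a birational map which commutes with all translations is a translation, and one which commutes with the diagonal torus is diagonal. This holds because each of these two abelian groups acts simply transitively on a dense open set. No non-trivial translation commutes with all the maps $(b^2x,by)$, and no non-trivial diagonal map commutes with both $(x+1,y)$ and $(x+y,y)$.

Consequently, $L(D_j)'\cap M=\mathbb C1$. By Lemma \ref{extend}, any $g\in\G$ with $gD_jg^{-1}\subseteq\G_1$ for some $j$ belongs to $\G_1$.

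Put $\nu=(x+y^2,y)$.Then
$$\nu\circ(b^2x+\alpha,\ by+\beta)\circ\nu^{-1}=(b^2x+2b\beta y+\alpha+\beta^2,\ by+\beta)\in H,$$
so $\nu\in\G_1$. Conjugating $\nu$ by the involution $(x/y,1/y)\in H$ gives $(x+1/y,y)$. Hence
$$\iota\circ(ax+\alpha y+\beta,\ by)\circ\iota=(ax+\alpha/y+\beta,\ y/b)\in\langle H,\nu\rangle\subseteq\G_1,$$
so $\iota\in\G_1$. By (C1), $\G_1=\G$. This proves Theorem \ref{A} for countable $K$.

\subsection{Arbitrary fields}\label{uncountable}
Let $K$ be uncountable. Then $\G$ is a directed union of icc groups, so it is icc. Call a subfield $k\subseteq K$ \emph{admissible} if it is countable, satisfies the hypothesis of Theorem \ref{A}, and $L(\Cr_2(k))=L(\La_k)$ for some $\La_k<\La$. Every element of $L(\G)=L(\La)$ has countable support in each of the two bases. By alternately enlarging a subfield of $K$ and a subgroup of $\La$, we see that every countable subset of $K$ lies in an admissible subfield.

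Fix an admissible $k_0$. By the countable case, we may assume that $\T\Cr_2(k_0)=\T\La_{k_0}$. Let $k\supseteq k_0$ be admissible, and choose a unitary $w\in L(\Cr_2(k))$ with $w\T\La_kw^*=\T\Cr_2(k)$. Then $w$ conjugates $D=\PGL_3(k_0)$ into $\T\Cr_2(k)$. The infinite simple group $D$ has no finite orbit on $\mathbb P^2(k)$. So a birational map commuting with $D$ has no point of indeterminacy; it is then linear, and hence trivial. Lemma \ref{extend} gives $w\in\T\Cr_2(k)$. Thus $\T\Cr_2(k)=\T\La_k$ for all such $k$, and $\T\G\subseteq\T\La$.
\hfill$\blacksquare$

\section{Proof of Corollary \ref{B}}

We first show that every isomorphism $\delta:\Cr_2(K)\to\Cr_2(K')$ is induced by a field isomorphism, up to conjugation. For $K=K'=\mathbb C$ this is the theorem of \cite{De06}. We include a proof which covers all our fields.

Put $H=\PGL_3(K)$ and $H'=\PGL_3(K')$. The groups listed in Lemma \ref{anti} contain no infinite group with property (T). This remains true over uncountable fields, since such a group is finitely generated.

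Let $R\subseteq K$ be an infinite finitely generated subring. By property (T) and (C2), $\delta(H_R)$ lies in the automorphism group of a smooth projective model. By the previous paragraph, it lies in exactly one conjugate of $H'$. This conjugate is then independent of $R$, so it contains $\delta(H)$. Arguing in the same way with $\delta^{-1}$, we may assume that $\delta(H)=H'$.

By the theorem of Schreier and van der Waerden \cite{SW28}, $K\cong K'$. Moreover, after composing with a field isomorphism and a conjugation, we may assume that $K=K'$ and that $\delta|_H$ is either the identity or the inverse transpose. The inverse transpose maps the translation group $W_2$ to a conjugate of $W_1=\{(x+\alpha y+\beta,y)\}$. But $W_2$ is its own centralizer in $\Cr_2(K)$, while $W_1$ commutes with $\nu\notin W_1$. Hence $\delta|_H$ is the identity.

In the notation of Section \ref{countable}, $\nu^{-1}\delta(\nu)$ now centralizes $D_1$, so $\delta(\nu)=\nu$. Then $\iota\,\delta(\iota)$ centralizes $D_2$, so $\delta(\iota)=\iota$. By (C1), $\delta$ is the identity.

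Together with Theorem \ref{A}, this proves the first assertion and shows that the natural map $\Aut(K)\to\Out(L(\Cr_2(K)))$ is onto. Suppose that a field automorphism induces an inner automorphism $\operatorname{Ad}(w)$. By Lemma \ref{extend}, $w\in\T u_g$ for some $g\in\Cr_2(K)$. This element normalizes $H$, so it is linear. It commutes with the elementary matrices over the prime field, so $g=e$. Hence the field automorphism is trivial.
\hfill$\blacksquare$

\section{Proof of Corollary \ref{C}}

Let $k$ be a countable algebraically closed field. The group $\Cr_2(k)$ is acylindrically hyperbolic \cite{CL13,Lo16} and icc. So its reduced C$^*$-algebra has a unique tracial state \cite[Theorem 2.35]{DGO17}. Every element of $\G$ lies in such a subgroup, hence $C^*_r(\G)$ also has a unique tracial state. Therefore $\theta$ preserves the canonical traces, and it extends to a $*$-isomorphism $L(\G)\to L(\La)$. Theorem \ref{A} now applies.
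\hfill$\blacksquare$

\begin{thebibliography}{CIOS23}
\bibitem[BaF20]{BaF20} U. Bader and A. Furman, \emph{Super-rigidity and non-linearity for lattices in products}, Compos. Math. 156 (2020).
\bibitem[BV14]{BV14} M. Berbec and S. Vaes, \emph{W$^*$-superrigidity for group von Neumann algebras of left-right wreath products}, Proc. Lond. Math. Soc. 108 (2014).
\bibitem[BlF13]{BlF13} J. Blanc and J.-P. Furter, \emph{Topologies and structures of the Cremona groups}, Ann. of Math. 178 (2013).
\bibitem[Ca11]{Ca11} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. 174 (2011).
\bibitem[CC19]{CC19} S. Cantat and Y. de Cornulier, \emph{Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem[CL13]{CL13} S. Cantat and S. Lamy, \emph{Normal subgroups in the Cremona group}, Acta Math. 210 (2013).
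\bibitem[CDD20]{CDD20} I. Chifan, A. Diaz-Arias and D. Drimbe, \emph{New examples of W$^*$ and C$^*$-superrigid groups}, arXiv:2010.01223.
\bibitem[CI18]{CI18} I. Chifan and A. Ioana, \emph{Amalgamated free product rigidity for group von Neumann algebras}, Adv. Math. 329 (2018), arXiv:1705.07350.
\bibitem[CIOS23]{CIOS23} I. Chifan, A. Ioana, D. Osin and B. Sun, \emph{Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity}, Ann. of Math. 198 (2023).
\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).
\bibitem[DGO17]{DGO17} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
\bibitem[De06]{De06} J. D\'eserti, \emph{Sur les automorphismes du groupe de Cremona}, Compos. Math. 142 (2006).
\bibitem[EJ10]{EJ10} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).
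\bibitem[GHW05]{GHW05} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005).
\bibitem[HPV13]{HPV13} C. Houdayer, S. Popa and S. Vaes, \emph{A class of groups for which every action is W$^*$-superrigid}, Groups Geom. Dyn. 7 (2013).
\bibitem[IPP08]{IPP08} A. Ioana, J. Peterson and S. Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. 200 (2008).
\bibitem[IPV13]{IPV13} A. Ioana, S. Popa and S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. 178 (2013).
\bibitem[KV17]{KV17} A. S. Krogager and S. Vaes, \emph{A class of II$_1$ factors with exactly two group measure space decompositions}, J. Math. Pures Appl. 108 (2017).
\bibitem[Lo16]{Lo16} A. Lonjou, \emph{Non simplicit\'e du groupe de Cremona sur tout corps}, Ann. Inst. Fourier 66 (2016).
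\bibitem[LU21]{LU21} A. Lonjou and C. Urech, \emph{Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. 170 (2021).
\bibitem[OA26a]{OA26a} OpenAI, \emph{An isomorphism of the free group factors}, preprint (2026), github.com/openai/math.
\bibitem[OA26b]{OA26b} OpenAI, \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint (2026), github.com/openai/math.
\bibitem[OA26c]{OA26c} OpenAI, \emph{The arithmetic category and stable recovery of lattice factors}, preprint (2026), github.com/openai/math.
\bibitem[Po06a]{Po06a} S. Popa, \emph{On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. 163 (2006).
\bibitem[Po06b]{Po06b} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups I}, Invent. Math. 165 (2006).
\bibitem[PV10]{PV10} S. Popa and S. Vaes, \emph{Group measure space decomposition of II$_1$ factors and W$^*$-superrigidity}, Invent. Math. 182 (2010).
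\bibitem[SW28]{SW28} O. Schreier and B. L. van der Waerden, \emph{Die Automorphismen der projektiven Gruppen}, Abh. Math. Sem. Univ. Hamburg 6 (1928).
\bibitem[Va13]{Va13} S. Vaes, \emph{One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor}, Math. Ann. 355 (2013).
\bibitem[Zh26]{Zh26} S. Zhou, \emph{ICC property (T) groups without W$^*$-superrigidity}, arXiv:2608.02327.
\bibitem[Zi84]{Zi84} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}

\end{document}
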